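\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}

\title{The exact uniqueness threshold for random H\"older velocity fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

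\begin{document}
\maketitle

\begin{abstract}
We consider autonomous $C^{\alpha-}$ random velocity fields on $\T^d$ that are sums of independent finite range fields, one for each dyadic scale. Colombo, Hess-Childs, and Rowan showed that such a field has a unique Lipschitz flow away from its zeros if $\alpha>1/2$ and moments of order greater than $d/(\alpha-1/2)$ are available. We prove uniqueness for all $\alpha\ge1/2$, using only first moments, as a case of an Osgood-type criterion. For $\alpha>1/2$ the flow is $C^{\alpha+1/2-}$, which is optimal. For $\alpha<1/2$, solutions with the same datum separate no faster than $t^{1/(1-2\alpha)-}$. In dimensions $d\ge3$ this exponent is attained by every stationary, nondegenerate, divergence-free field with all moments. In particular, the Gaussian field with power law spectrum in $d\geq3$ has a unique flow away from its zeros if and only if $\alpha\ge1/2$.
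\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the ordinary differential equation
\begin{equation}\label{eq:ode}
\dot X_t=U(X_t),\qquad X_0=y,
\end{equation}
and the continuity equation
\begin{equation}\label{eq:pde}
\partial_tf+\nabla\cdot(Uf)=0,\qquad f(0,\cdot)=\phi,
\end{equation}
for a random field $U:\T^d\to\R^d$, $d\ge2$, that is H\"older continuous but not Lipschitz. Colombo, Hess-Childs, and Rowan~\cite{CHR} discovered that randomness can restore uniqueness here. The large scales of $U$ sweep a particle across the small scales, whose effects then mostly cancel. We work in their setting.

\begin{assumption}\label{a:main}
$U=\sum_{j\ge0}u^j$, where the $u^j$ are independent random $C^2$ fields. For $j\ge1$, $u^j$ is centered, and its restrictions to any two Borel sets at distance at least $2^{-j}$ are independent.
\end{assumption}

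Put $\|u\|_{j,S}:=\max_{0\le k\le2}2^{-kj}\sup_S|\nabla^ku|$ and $\|u\|_j:=\|u\|_{j,\T^d}$. Our regularity hypothesis, with exponent $\alpha\in(0,1)$, is
\begin{equation}\label{eq:H}
\sup_{j\ge1}2^{\alpha j}\,\E\|u^j\|_j<\infty.
\end{equation}
It implies $U\in C^{\alpha-}$ almost surely. Let $Z:=\{U=0\}$.

The main theorem of~\cite{CHR}, Theorem~1.2 there, gives a unique bi-Lipschitz flow away from $Z$ when $\alpha>1/2$ and~\eqref{eq:H} holds with an $L^p$ norm, $p>d/(\alpha-1/2)$, in place of the expectation. Our first result includes the critical exponent, lowers $p$ to $1$, and finds the regularity of the flow.

\begin{theorem}\label{t:main}
Let $\alpha\in[1/2,1)$, and let $U$ satisfy Assumption~\ref{a:main} and~\eqref{eq:H}. Almost surely, every point of $\T^d\setminus Z$ lies on exactly one maximal integral curve of $U$ in $\T^d\setminus Z$. If $\alpha>1/2$, the resulting local flow $(t,y)\mapsto X_t(y)$ is locally $C^{1,\nu}$ for every $\nu<\alpha-1/2$.
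\end{theorem}

The bi-Lipschitz estimate of~\cite{CHR} follows by compactness. Section~\ref{s:examples} shows that the flow need not be $C^{1,\alpha-1/2}$, that it need not be Lipschitz when $\alpha=1/2$, and that uniqueness can fail on $Z$ for every $\alpha<1$.

The uniqueness statement is a case of the following criterion. Define
\[
a_j:=\min\Big\{\E\|u^j\|_j,\ \sup_x\big(\E\|u^j\|_{j,B(x,2^{-j})}^2\big)^{1/2}\Big\},\qquad S_N:=1+\sum_{j=1}^N2^ja_j^2.
\]
The local second moment matters for Gaussian fields, whose global suprema carry an extra factor $j^{1/2}$.

\begin{theorem}\label{t:osgood}
Let $U$ satisfy Assumption~\ref{a:main}, and~\eqref{eq:H} for some $\alpha>0$. If $\sum_N1/S_N=\infty$, then the uniqueness conclusion of Theorem~\ref{t:main} holds.
\end{theorem}

We turn to $\alpha<1/2$. Let $R_t(y)$ be the diameter of $\{X_t:X\text{ solves~\eqref{eq:ode}}\}$. In~\cite[Theorem 1.7]{CHR} it is shown, under all moments, that $R_t(y)\lesssim t^{\frac{1-\alpha}{1-2\alpha}-\ep}$ for fixed $y\notin Z$, and the exponent $\frac1{1-2\alpha}$ is conjectured. We prove the conjecture, uniformly in $y$.

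\begin{theorem}\label{t:upper}
Let $\alpha\in(0,1/2)$, and let $U$ satisfy Assumption~\ref{a:main} and~\eqref{eq:H}. Almost surely, for every $\ep>0$ and compact $\mathcal K\subset\T^d\setminus Z$ there is $M<\infty$ such that
\[
R_t(y)\le Mt^{\frac1{1-2\alpha}-\ep}\qquad\text{for all }y\in\mathcal K,\ t\in(0,1].
\]
\end{theorem}

Nonuniqueness below the threshold was known for specially built fields in $d\ge4$, in which a particle meets one scale at a time~\cite[Theorem 1.6]{CHR}. We show that it is the rule.

\begin{assumption}\label{a:nd}
The dimension is $d\ge3$, the $u^j$ with $j\ge1$ are stationary, and the following hold with $Q_j(x):=\E\,u^j(x)\otimes u^j(0)$.
\begin{enumerate}
\item[(i)] $\sup_{j\ge1}2^{\alpha jp}\,\E\|u^j\|^p_{j,B(0,2^{-j})}<\infty$ for every $p\ge1$.
\item[(ii)] There is $c>0$ such that $\int_{|s|\le2^{-j}}e\cdot Q_j(sn)e\,ds\ge c2^{-(1+2\alpha)j}$ for all large $j$ and all orthogonal unit vectors $e,n$.
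\item[(iii)] Either \textup{(a)} $\nabla\cdot u^j=0$ for all $j\ge0$, or \textup{(b)} $Q_j(x)$ is a multiple of the identity for all $x$ and $j\ge1$.
\end{enumerate}
\end{assumption}

Condition (ii) says that transverse components of $u^j$, integrated along a line, have fluctuations of central limit size.

\begin{theorem}\label{t:lower}
Let $\alpha\in(0,1/2)$, and let $U$ satisfy Assumptions~\ref{a:main} and~\ref{a:nd}.
\begin{enumerate}
\item For every $y$, almost surely on $\{U(y)\ne0\}$,
\begin{equation}\label{eq:rate}
\sup_{0\le s\le t}R_s(y)=t^{\frac1{1-2\alpha}+o(1)}\qquad\text{as }t\to0.
\end{equation}
In particular,~\eqref{eq:ode} has more than one solution on every interval $[0,h]$.
\item In case \textup{(a)}, almost surely on $\{U\not\equiv0\}$, for every $h>0$ there is a bounded $\phi$ for which~\eqref{eq:pde} has two distinct bounded solutions on $[0,h]$.
\end{enumerate}
\end{theorem}

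For $b\in\{0,1\}$, let $U^{\alpha,b}$ be the centered stationary Gaussian field with covariance
\[
\sum_{k\in\Z^d\setminus\{0\}}|k|^{-d-2\alpha}\Big(I-b\frac{k\otimes k}{|k|^2}\Big)e^{2\pi ik\cdot x}.
\]
For these fields we obtain a complete dichotomy.

\begin{corollary}\label{c:gauss}
Let $d\ge3$, $\alpha\in(0,1)$, and $U=U^{\alpha,b}$. If $\alpha\ge1/2$, then almost surely integral curves are unique in $\T^d\setminus Z$. If $\alpha<1/2$, then~\eqref{eq:rate} holds almost surely for each $y$. For $b=1$, uniqueness of bounded solutions of~\eqref{eq:pde} almost surely holds if $\alpha\ge1/2$ and almost surely fails if $\alpha<1/2$.
\end{corollary}

These results settle Problems~1 and~3 of~\cite{CHR} for autonomous fields, and Problem~4 for autonomous fields with $\alpha<1$.

Section~\ref{s:outline} explains the method, Section~\ref{s:background} discusses related work, and Section~\ref{s:examples} treats examples. Sections~\ref{s:setup} and~\ref{s:step} develop the decomposition on which all the proofs rest. Theorems~\ref{t:main}--\ref{t:upper} are proved in Section~\ref{s:stability}, and Theorem~\ref{t:lower} in Section~\ref{s:ill}.

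\section{Outline of the main ideas}\label{s:outline}

\subsection{A heuristic for the criterion}

A particle crossing $u^j$ at unit speed receives $2^j$ kicks per unit time. Each kick distorts small displacements by a factor of about $1\pm a_j$. If the kicks were martingale differences, their variances would add, and a pair at distance $2^{-N}$ would need time about $1/S_N$ to double its distance. This suggests Theorem~\ref{t:osgood} and the rate~\eqref{eq:rate}. At $\alpha=1/2$ we have $S_N\approx N$, so the scales must be treated together: summing separate estimates by the triangle inequality would replace $N$ by $N^2$.

\subsection{Proving uniqueness: revealing the coarse scales first}

We use one spatial coordinate as time and cut each $u^j$ into martingale differences supported in thin slabs. We then switch these pieces on one by one, each a few of its own lengths ahead of the particle. Coarse pieces are thus revealed earlier than the fine pieces they overlap.

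After each step we record the position the particle would have at a fixed final time if no more pieces were added. When a piece of scale $j$ is switched on, no finer piece lies ahead of it. The predicted position therefore changes by a map that is smooth at scale $2^{-j}$. The derivative of this map differs from the identity by $O(a_j)$, with conditional mean $O(a_j^2)$. The flow of $\sum_{j\le N}u^j$ is exactly a composition of such maps, and the moments of its derivative grow at rate $O(S_N)$. A deterministic telescoping argument then compares an arbitrary solution, adapted or not, with this smooth flow.

\subsection{Proving nonuniqueness: a Lyapunov function}

In the stationary case we compute the first two moments of a step to leading order. The transverse separation $D\in\R^{d-1}$ of two particles behaves like a diffusion with generator $\frac12\cA(D):\nabla^2$, where $\cA(D)\approx|D|^{1+2\alpha}I$. We construct $f\approx|D|^{1-2\alpha}$ with $\frac12\cA:\nabla^2f\ge1$, and show that $f(D)$ has a positive drift for the true dynamics too. This bounds the time needed to reach a given distance, however small the initial distance is.

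\section{Background and discussion}\label{s:background}

The closest work is~\cite{CHR}, which introduced the setting, identified the threshold, and predicted the exponents $\alpha+1/2$ and $1/(1-2\alpha)$. Its proofs estimate each scale separately along a trajectory and then use nonlinear Young integration. We borrow two devices from it: the use of a spatial coordinate as time, and the recentering of a truncated field by a rare independent correction. In the language of~\cite[Definition 3.1]{CHR}, the rate~\eqref{eq:rate} says that the effective Lagrangian regularity is exactly $2\alpha$.

\subsection{White noise limits and synthetic turbulence}

Diffusion limits for a weak random field with a strong mean drift go back to Kesten and Papanicolaou~\cite{KP}. Fannjiang~\cite{Fan} obtained the white-in-time Kraichnan model as a scaling limit of colored flows. For the Kraichnan model, splitting of trajectories is well understood~\cite{BGK,LR}, and white-in-time flows with critical logarithmic moduli were studied in~\cite{Mal,FZ}. Our results are analogues for a single autonomous field.

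At $\alpha=1/3$,~\eqref{eq:rate} gives a squared separation $t^{6+o(1)}$. This is the exponent predicted on physical grounds for synthetic turbulence with sweeping by Thomson and Devenish~\cite{TD}; see also Eyink and Benveniste~\cite{EB}.

The restriction $d\ge3$ is necessary in the divergence-free case, because in the plane the stream function forces uniqueness away from zeros; see the discussion in~\cite[Section 3]{CHR}. Random fields with such conserved quantities are studied in~\cite{BBDM}.

\subsection{Sources of the techniques}

The decomposition of one scale into martingale differences is in the spirit of Gordin~\cite{Gor}. The predicted final position plays the role of a corrector in the perturbed test function method~\cite{Kus}. The passage from moment bounds to a flow of diffeomorphisms follows Kunita~\cite{Kun}, and the use of a regular flow to control arbitrary solutions follows Shaposhnikov's proof of Davie's theorem~\cite{Sha}. In Section~\ref{s:ill} we use Aizenman's avoidance argument~\cite{Aiz} and Ambrosio's link between uniqueness for~\eqref{eq:pde} and stability of flows~\cite{Amb}.

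\subsection{What remains open}

We do not treat the time-dependent fields of~\cite{CHR}, the behavior of Gaussian fields at their zeros, or the effect of molecular diffusion. We do not know whether stationarity can be dropped from Theorem~\ref{t:lower}, and we do not prove that the criterion of Theorem~\ref{t:osgood} is sharp at the level of logarithmic corrections.

\section{Examples}\label{s:examples}

\subsection{Gaussian fields}

\begin{proof}[Proof of Corollary~\ref{c:gauss}]
By~\cite[Proposition 6.1]{CHR} and its proof, $U^{\alpha,b}$ has the law of a sum of smooth stationary Gaussian fields satisfying Assumption~\ref{a:main}, all divergence-free if $b=1$. For $j\ge1$ their covariances are $Q_j(x)=4^{-\alpha j}Q(2^jx)$. Here $Q$ is smooth and supported in the unit ball, and $\hat Q(k)=\varrho(|k|)(I-b\,k\otimes k/|k|^2)$ with $\varrho\ge0$, $\varrho\not\equiv0$.

Scaling and Sobolev embedding give Assumption~\ref{a:nd}(i). Hence $a_j\le C2^{-\alpha j}$, and a union bound gives~\eqref{eq:H} for every exponent below $\alpha$. The integral in (ii) equals
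\[
2^{-(1+2\alpha)j}\int_{n^\perp}\varrho(|k|)\Big(1-b\frac{(k\cdot e)^2}{|k|^2}\Big)dk,
\]
and the last integral is a positive constant when $d\ge3$. Condition (iii) is clear, and $U(y)\ne0$ almost surely. Theorems~\ref{t:osgood} and~\ref{t:lower} now give everything except uniqueness for~\eqref{eq:pde}.

For that we use~\cite[Propositions 11.2 and 11.3]{CHR}: bounded solutions are unique for a divergence-free $C^\theta$ field whose integral curves are unique off $Z$, provided the $r$-neighborhood of $Z$ has measure $o(r^{1-\theta})$. By~\cite[Proposition 6.1]{CHR} this measure is almost surely $o(r^{\theta d})$ for every $\theta<\alpha$. Take $\theta=1/3$.
\end{proof}

\subsection{Optimality of Theorem~\ref{t:main}}

\emph{The regularity of the flow.} Let $\alpha\in[1/2,1)$ and write $x=(x_1,x')$. Take a nonzero smooth $\phi$ with values in $[0,1/2]$, supported in $\{|x_1|<1/8,\ 1/8<|x'|<1/4\}$. With independent uniform signs $\xi_{j,\ell}$, set
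\[
u^0=e_1,\qquad u^j=2^{-\alpha j}\sum_{0\le\ell<2^j}\xi_{j,\ell}\,\phi(2^jx-\ell e_1)\,e_1.
\]
Assumption~\ref{a:main} and~\eqref{eq:H} hold. The orbits are circles with period $\tau(x')=\int_0^1U_1^{-1}dx_1$. We have $\tau=1$ at $x'=0$ and on the spheres $|x'|=2^{-j}$. If $c_0:=\int\phi(s,x_*')\,ds>0$, then
\[
\tau(2^{-j}x'_*)=1-c_02^{-(1+\alpha)j}\sum_\ell\xi_{j,\ell}+O(4^{-\alpha j}).
\]
Almost surely $\limsup_j2^{-j/2}|\sum_\ell\xi_{j,\ell}|=\infty$, so $|\tau(x')-1|/|x'|^{\alpha+1/2}$ is unbounded. Thus $\tau$, and with it the flow, is not $C^{1,\alpha-1/2}$ if $\alpha>1/2$ and not Lipschitz if $\alpha=1/2$.

\emph{The zero set.} Let $\alpha<\theta<1$, and let $\chi\ge0$ be smooth and positive exactly on $(1/16,1/4)$. Put $\psi=x_2\chi(|x|)$ and $\phi=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. Let $\xi_j$ be independent, equal to $1-1/p_j$ with probability $p_j=2^{-(\theta-\alpha)j}$ and to $1$ otherwise. The fields $u^0=0$ and $u^j=\xi_j2^{-\theta j}\phi(2^jx)$ are divergence-free and satisfy Assumption~\ref{a:main}, with $\|u^j\|_j\le C2^{-\alpha j}$ surely. Almost surely $\xi_j=1$ for all large $j$. Then $U(0)=0$, while $U(se_1)$ is a multiple of $e_1$ with coefficient at least $cs^\theta$ for small $s>0$. So a nonconstant solution leaves the origin.

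\section{Setup and notation}\label{s:setup}

\subsection{A spatial coordinate as time}

Consider a point outside $Z$. After permuting, reflecting, and translating coordinates, we may assume that it lies in the interior of the strip $[0,1/4]\times\T^{d-1}$, and that near it $U$ takes values in
\[
\cV_\lambda:=\{v=(v_1,v'):v_1\ge\lambda,\ |v|\le1/\lambda\}
\]
for some $\lambda>0$. Fix $F\in C_c^\infty(\R^d;\R^d)$ with $F(v)=(v',1)/v_1$ on $\cV_\lambda$. From now on $t$ denotes $x_1$. We parametrize an integral curve by $t$ and record $z_t=(x'_t,\tau_t)\in\R^d$, its other coordinates and its elapsed time. Then
\[
\dot z_t=F(U(t,z_t)),
\]
where fields are periodic in $x'$ and independent of the clock $\tau$. In this region integral curves are Lipschitz graphs over $t$, traversed at speed comparable to one. So for two of them, $X$ and $\tilde X$, and for $\tau=\tau_t$,
\begin{equation}\label{eq:transfer}
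c|x'_t-\tilde x'_t|\le|X_\tau-\tilde X_\tau|\le C|z_t-\tilde z_t|.
\end{equation}

\subsection{Martingale pieces}

Fix $\alpha'\in(0,\alpha)$ and $\eta\in[0,\alpha'/4]$. We take $\eta=0$ in Section~\ref{s:stability}, and $\eta>0$ in Section~\ref{s:ill}. Set
\[
A_j:=2^{-\alpha'j},\qquad L_j:=2^{\eta j},\qquad h_j:=L_j2^{-j},\qquad\kappa_j:=L_jA_j.
\]
Let $\cF^j_0$ be trivial. For $\ell\ge1$, let $\cF^j_\ell$ be generated by $u^j$ on the part of the strip where $t\le\ell h_j$. For $0\le\ell<1/(4h_j)$, define on the strip
\[
\hat w^{j,\ell}:=\E[u^j\mid\cF^j_{\ell+1}]-\E[u^j\mid\cF^j_\ell].
\]
Norms of these pieces are taken over the strip. We have $u^j=\sum_\ell\hat w^{j,\ell}$. By centering and finite range,
\begin{equation}\label{eq:support}
\begin{aligned}
\hat w^{j,\ell}&=0&&\text{unless }\ell h_j\le t\le(\ell+1)h_j+2^{-j},\\
\hat w^{j,\ell}&=u^j&&\text{if }\ell h_j+2^{-j}\le t\le(\ell+1)h_j.
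\end{aligned}
\end{equation}
In particular, $\hat w^{j,\ell}$ is supported over $I_{j,\ell}:=[\ell h_j,(\ell+2)h_j]$.

We truncate the pieces and recenter them as in~\cite[Proposition 10.1]{CHR}. With independent uniform variables $\upsilon_{j,\ell}$ on $[0,1]$, and omitting indices, put
\[
\bar w:=\hat w\one_{\{\|\hat w\|_j\le A_j\}},\qquad\mu:=\E[\bar w\mid\cF^j_\ell],\qquad w:=\bar w-A_j\frac{\mu}{\|\mu\|_j}\one_{\{\upsilon<\|\mu\|_j/A_j\}}.
\]
Then $\E[w^{j,\ell}\mid\cF^j_\ell]=0$ and $\|w^{j,\ell}\|_j\le2A_j$. The first line of~\eqref{eq:support} holds for $w^{j,\ell}$, and $w^{j,\ell}$ is divergence-free if $u^j$ is.

\begin{lemma}\label{l:trunc}
Let $\bar a_j:=\E\|u^j\|_j$. For large $j$ there are random variables $\chi_{j,\ell}\ge0$ with
\[
\|\hat w^{j,\ell}\|_j\le4\bar a_j+\chi_{j,\ell},\qquad\sum_\ell\E\chi_{j,\ell}\le12\bar a_j,\qquad\sum_\ell\P(w^{j,\ell}\ne\hat w^{j,\ell})\le48\bar a_j/A_j.
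\]
\end{lemma}

\begin{proof}
Let $B_\ell=\|u^j\|_{j,S}$, where $S$ is the part of the strip over $I_{j,\ell}$. Along each residue class modulo $3$ the $B_\ell$ are independent. Also $\P(\max_\ell B_\ell\le2\bar a_j)\ge1/2$. Splitting according to the first index at which $2\bar a_j$ is exceeded gives $\bar a_j\ge\frac12\sum\E[B_\ell\one_{\{B_\ell>2\bar a_j\}}]$ on each class.

Let $\chi_{j,\ell}$ be the sum of the conditional expectations of $(B_\ell-2\bar a_j)_+$ given $\cF^j_\ell$ and given $\cF^j_{\ell+1}$. This gives the first two claims. Once $A_j\ge8\bar a_j$, we have $\|\hat w-\bar w\|_j\le2\chi$. Since $\mu=-\E[\hat w-\bar w\mid\cF^j_\ell]$, each of the events $\bar w\ne\hat w$ and $w\ne\bar w$ has probability at most $2\E\chi/A_j$.
\end{proof}

Let $\Omega_J$ be the event that $w^{j,\ell}=\hat w^{j,\ell}$ for all $j>J$ and all $\ell$, and that $\sum_{j>J}\sum_\ell\chi_{j,\ell}\le1$. Almost surely $\Omega_J$ occurs for all large $J$. Also $\sup_j\|u^j\|_j/A_j<\infty$ almost surely.

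Fix $K$, a large $J$, and an interval $\cI\subset[0,1/4]$ of length $2^{-J}$. \emph{We condition on $u^0,\dots,u^J$ and assume that $\|u^j\|_j\le KA_j$ for $j\le J$.} For $N\ge J$, put
\[
U^N:=\sum_{j\le J}u^j+\sum_{J<j\le N}\sum_\ell w^{j,\ell},\qquad V^N:=F(U^N),\qquad V:=\lim_NV^N,
\]
and let $\Phi^N_{s,t}$ be the flow of $V^N$. On $\Omega_J$ we have $V=F(U)$. Almost surely, countably many choices of coordinates, $\lambda$, $K$, $J$, and $\cI$ cover $\T^d\setminus Z$. It therefore suffices to study
\begin{equation}\label{eq:chart}
\dot z_t=V(t,z_t),\qquad t\in\cI,
\end{equation}
almost surely on $\Omega_J$.

Constants $C,c>0$ may depend on $d,\alpha,\alpha',\eta,F,K$, and the constants in the hypotheses, but not on $J$ or $N$. We take $J$ large in terms of them. Note that
\begin{equation}\label{eq:bare}
\|V^N\|_{C^{\alpha'}}\le C,\qquad|\nabla V^N|\le C2^NA_N,\qquad|V-V^N|\le CA_N.
\end{equation}

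\subsection{The order of the steps}

Fix $s<T$ in $\cI$ and $N>J$. A \emph{step} is a pair $(j,\ell)$ with $J<j\le N$ and $I_{j,\ell}\cap(s,T)\ne\emptyset$. Its \emph{reveal time} is $\theta:=(\ell-3)h_j$. Number the steps $m=1,\dots,M$ by increasing reveal time, breaking ties by increasing $j$. We write $j(m)$, $w_m$, $\theta_m$, and $I_m=[\theta_m+3h_{j(m)},\theta_m+5h_{j(m)}]$. There are at most $(T-s)/h_j+3$ steps of scale $j$. The order has three properties.
\begin{enumerate}
\item[(O1)] The pieces $w_{m'}$ with $m'\ge m$ vanish for $t\le\theta_m$.
\item[(O2)] Among the steps $m'\le m$, at most five of each scale have $\sup I_{m'}>\theta_m$.
\item[(O3)] If $m'\le m$ and $j(m')>j(m)$, then $\sup I_{m'}\le\inf I_m$.
\end{enumerate}
The first two are immediate. The third holds because $5h_{j+1}\le5\cdot2^{-3/4}h_j\le3h_j$.

Let $\cG_m$ be generated by $\cF^j_{\ell+1}$ and $\upsilon_{j,\ell}$ for the first $m$ steps $(j,\ell)$, and write $\E_m=\E[\,\cdot\mid\cG_m]$. By independence of the scales, $\E_{m-1}w_m=0$. Put
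\[
U_m:=U^J+w_1+\dots+w_m,\qquad V_m:=F(U_m).
\]
Let $\varphi^m_{t,t'}$ be the flow of $V_m$ from time $t$ to time $t'$, and let $Y_m:=\varphi^m_{s,T}$. Writing $[t_-,t_+]:=I_m\cap[s,T]$, we have
\begin{equation}\label{eq:comp}
Y_M=\Phi^N_{s,T},\qquad Y_m=G_m\circ Y_{m-1},\qquad G_m=\mathrm{id}+g_m:=\varphi^m_{t_-,T}\circ(\varphi^{m-1}_{t_-,T})^{-1}.
\end{equation}
By (O3), \emph{the map $G_m$ attached to a given pair $(j,\ell)$ does not depend on $N$}.

\section{A one-step lemma}\label{s:step}

Let $\cC(t_0,z_0):=\{(t,z):t_0\le t\le T,\ |z-z_0|\le\|F\|_\infty(t-t_0)\}$. This cone is convex, and forward trajectories of any $V_m$ that start in it stay in it.

\begin{lemma}\label{l:step}
Let $m$ be a step of scale $j$.
\begin{enumerate}
\item[(i)] For $t,t'\in[s\vee\theta_m,T]$, the matrices $\nabla\varphi^m_{t,t'}$ and $\nabla\varphi^{m-1}_{t,t'}$ are within $C\kappa_J\le1/10$ of $I$.
\item[(ii)] We have $|\nabla^kg_m|\le C\kappa_j2^{(k-1)j}$ for $k=0,1,2$, and $|\E_{m-1}\nabla^kg_m|\le C\kappa_j^22^{(k-1)j}$ for $k=0,1$.
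\item[(iii)] Given $z$, suppose $\|w_{m'}\|_{j(m'),\cC(t_-,z)}\le\beta_{m'}\le2A_{j(m')}$ for $m'\le m$. Set
\[
\Gamma_m:=2^{J-j}A_J+\sum_{m'\le m,\ \sup I_{m'}>t_-}2^{j(m')-j}\beta_{m'}.
\]
Then $\beta_m\le\Gamma_m\le CA_j$, and
\[
\nabla g_m\big(\varphi^{m-1}_{t_-,T}(z)\big)=\xi_m+O(L_j^2\beta_m\Gamma_m),\qquad|\xi_m|\le CL_j\beta_m,
\]
where $\xi_m$ is a linear function of $w_m$ determined by $z$ and $U_{m-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (O2), $\int_{s\vee\theta_m}^T\|\nabla U_m(t)\|_\infty\,dt\le CA_J+C\sum_{k>J}\kappa_k\le C\kappa_J$, and likewise for $U_{m-1}$. Gr\"onwall's inequality gives (i).

For (iii), write $\varphi=\varphi^{m-1}$ and $W=V_m-V_{m-1}$, and drop the subscripts from $w_m,\beta_m,\Gamma_m,L_j$. By (O2) and (O3), the sum defining $\Gamma$ has at most five terms of each scale $k\le j$, and no others. Thus $\Gamma\le CA_j$. On $\cC(t_-,z)$ we have, for $i=m-1,m$,
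\[
|\nabla U_i|\le C2^j\Gamma,\qquad\int_{t_-}^T\sup|\nabla^2U_i(t,\cdot)|\,dt\le CL2^j\Gamma.
\]
Since $|\nabla^2V_i|\le C(|\nabla^2U_i|+|\nabla U_i|^2)$, the equation of second variation gives
\begin{equation}\label{eq:second}
|\nabla^2\varphi^i_{t,T}(z')|\le CL2^j\Gamma\qquad\text{for }(t,z')\in\cC(t_-,z).
\end{equation}

Let $z_t=\varphi^m_{t_-,t}(z)$, $\bar z_t=\varphi_{t_-,t}(z)$, and $P=\nabla\varphi_{t_-,T}(z)$. Differentiating $\varphi_{t',t}(z_{t'})$ in $t'$ gives
\begin{equation}\label{eq:AG}
z_t-\bar z_t=\int_{t_-}^{t\wedge t_+}\nabla\varphi_{t',t}(z_{t'})\,W(t',z_{t'})\,dt'.
\end{equation}
At $t=T$ the left side is $g_m(\bar z_T)$. As $|W|\le C\beta$ on the cone, $|z_t-\bar z_t|\le Ch_j\beta$. Hence, for $t\in[t_-,t_+]$ and $k=0,1$,
\begin{gather*}
\nabla\varphi_{t,T}(z_t)=P+O(L\Gamma),\qquad\nabla_zz_t=I+O(L\Gamma),\\
\nabla^kW(t,z_t)=\big(DF(U_{m-1})\nabla^kw\big)(t,\bar z_t)+O(2^{kj}L\beta\Gamma).
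\end{gather*}
Insert these into~\eqref{eq:AG} at $t=T$ and into its derivative in $z$. By~\eqref{eq:second}, the term of the derivative that contains $\nabla^2\varphi_{t',T}$ is $O(L^2\beta\Gamma)$. We get
\begin{align*}
g_m(\bar z_T)&=P\int_{t_-}^{t_+}\big(DF(U_{m-1})w\big)(t,\bar z_t)\,dt+O(2^{-j}L^2\beta\Gamma),\\
\nabla g_m(\bar z_T)&=P\int_{t_-}^{t_+}\big(DF(U_{m-1})\nabla w\big)(t,\bar z_t)\,dt\;P^{-1}+O(L^2\beta\Gamma).
\end{align*}
This proves (iii). Both main terms are linear in $w$ with $\cG_{m-1}$-measurable coefficients, so they have zero conditional mean. Taking $\beta_{m'}=2A_{j(m')}$ gives (ii) for $k\le1$. The case $k=2$ follows from~\eqref{eq:comp},~\eqref{eq:second}, and (i).
\end{proof}

\section{Stability estimates}\label{s:stability}

In this section $\eta=0$, so $h_j=2^{-j}$ and $\kappa_j=A_j$. The main estimate is the following. Its proof is deferred to Section~\ref{ss:moments}.

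\begin{proposition}\label{p:moments}
For every $q\ge1$, $z\in\R^d$, and $m\le M$,
\begin{align}
\E|\nabla Y_m(z)|^q+\E|\nabla Y_m(z)^{-1}|^q&\le C_q\exp\Big(C_q(T-s)\sum_{j\le N}2^jA_j^2\Big),\label{eq:mom1}\\
\E\big[|\nabla\Phi^N_{s,T}(z)|^q\one_{\Omega_J}\big]&\le C_q\exp\big(C_q(T-s)S_N\big).\label{eq:mom2}
\end{align}
\end{proposition}

\subsection{Proof of Theorem~\ref{t:osgood}: comparison with the smooth flows}

\begin{lemma}\label{l:uniform}
Let $\ep>0$, $q>(6+2d)/\ep$, $q>d$, and $\tau_N>0$. Suppose that $\E[|\nabla\Phi^N_{s,t}(z)|^q\one_{\Omega_J}]\le C2^N$ for all $z$ and all $s,t\in\cI$ with $0\le t-s\le\tau_N$. Then almost surely on $\Omega_J$, for all large $N$, all such $s,t$, and all $z,z'$,
\begin{equation}\label{eq:lip}
|\Phi^N_{s,t}(z)-\Phi^N_{s,t}(z')|\le2^{\ep N}(|z-z'|+4^{-N}).
\end{equation}
Moreover, every solution of~\eqref{eq:chart} and every partition $s=t_0<\dots<t_n=t$ satisfy
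\begin{align}
|z_t-\Phi^N_{s,t}(z_s)|&\le2^{\ep N}\sum_{i<n}\big(|z_{t_{i+1}}-\Phi^N_{t_i,t_{i+1}}(z_{t_i})|+4^{-N}\big),\label{eq:tele}\\
|z_t-\Phi^N_{s,t}(z_s)|&\le C2^{\ep N}A_N(t-s+2^{-N}).\label{eq:shadow}
\end{align}
\end{lemma}

\begin{proof}
There are at most $16^N$ admissible pairs $s,t\in4^{-N}\Z$. By Markov's inequality and Borel--Cantelli, eventually $\|\nabla\Phi^N_{s,t}\|_{L^q([0,1]^d)}\le2^{6N/q}$ for all of them. The gradient is periodic, and $r^{1-d/q}\le4^{Nd/q}(r+4^{-N})$. Morrey's inequality therefore gives~\eqref{eq:lip} for these pairs, with constant $C2^{(6+2d)N/q}$. Trajectories move by $O(4^{-N})$ between grid times, so~\eqref{eq:lip} follows in general.

Telescoping $\Phi^N_{t_i,t}(z_{t_i})$ in $i$ gives~\eqref{eq:tele}. If the mesh is at most $2^{-N}$, each summand is $O(2^{-N}A_N)$ by~\eqref{eq:bare} and Gr\"onwall's inequality. This gives~\eqref{eq:shadow}.
\end{proof}

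\begin{proof}[Proof of Theorem~\ref{t:osgood}]
By~\eqref{eq:mom2}, Lemma~\ref{l:uniform} applies with $\ep=\alpha'/2$ and $\tau_N=cN/S_N$. Fix an integer $n>2/\alpha'$. By~\eqref{eq:lip} and~\eqref{eq:shadow}, for large $N$, two solutions of~\eqref{eq:chart} that are within $2^{-N}$ at some time stay within $C2^{-\alpha'N/2}\le2^{-N/n}$ for a further time $\tau_N$.

Take two solutions that agree at time $s$, and apply this with $N=n^k$ for $k=k_1,k_1-1,\dots,k_0$. They stay within $2^{-n^{k_0-1}}$ for time $\sum_{k=k_0}^{k_1}\tau_{n^k}$, or until the end of $\cI$. Since $S_N$ is nondecreasing,
\[
\sum_k\frac{n^{k+1}}{S_{n^k}}\ge\sum_N\frac1{S_N}=\infty.
\]
Letting $k_1\to\infty$ and then $k_0\to\infty$ shows that the solutions agree after time $s$. This is forward uniqueness near every point outside $Z$. Backward uniqueness follows by considering $-U$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}: regularity of the flow}

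\begin{lemma}\label{l:gronwall}
Let $q\ge2$, $r\ge0$, and $\sum_m\delta_m^2\le B$. Let $K_m$ be adapted, and put $k_m=\|K_m\|_{L^q}+r$. If
\[
\|K_m-K_{m-1}\|_{L^q}\le\delta_mk_{m-1},\qquad\|\E_{m-1}(K_m-K_{m-1})\|_{L^q}\le\delta_m^2k_{m-1},
\]
then $k_m\le C(q,B)k_0$.
\end{lemma}

\begin{proof}
Apply the inequalities of Burkholder and Minkowski to the martingale part, and Cauchy--Schwarz to the predictable part. This gives $k_m^2\le Ck_0^2+C\sum_{i\le m}\delta_i^2k_{i-1}^2$. Conclude by the discrete Gr\"onwall inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $\alpha\ge1/2$ we have $S_N\le CN$, so Theorem~\ref{t:osgood} gives uniqueness. Now let $1/2<\alpha'<\alpha$ and $0<\nu<\alpha'-1/2$. The right side of~\eqref{eq:mom1} is bounded uniformly in $N$. In particular, $\|Y_m(z)-Y_m(z')\|_{L^q}\le C_q|z-z'|$.

For a step of scale $j$, put $\delta_m=C_qA_j2^{\nu j}$, so that $\sum_m\delta_m^2\le C_q$. For points $p,p'$ at distance $r$, Lemma~\ref{l:step}(ii) gives
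\begin{align*}
|\nabla g_m(p)-\nabla g_m(p')|&\le CA_j2^{\nu j}r^\nu,\\
|\E_{m-1}(\nabla g_m(p)-\nabla g_m(p'))|&\le C\min(A_j^2,A_j2^jr)\le CA_j^24^{\nu j}r^\nu,
\end{align*}
where we used $A_j\ge2^{-j}$. Let $K_m=\nabla Y_m(z)-\nabla Y_m(z')$. With $p=Y_{m-1}(z)$ and $p'=Y_{m-1}(z')$,
\[
K_m-K_{m-1}=\nabla g_m(p)K_{m-1}+\big(\nabla g_m(p)-\nabla g_m(p')\big)\nabla Y_{m-1}(z').
\]
Also $|K_0|\le CA_J\min(1,2^J|z-z'|)\le C|z-z'|^\nu$. H\"older's inequality and Lemma~\ref{l:gronwall} yield
\[
\|\nabla\Phi^N_{s,t}(z)-\nabla\Phi^N_{s,t}(z')\|_{L^q}\le C_q|z-z'|^\nu\qquad\text{for all }s\le t\text{ in }\cI.
\]
Consequently, for a unit vector $e$, the vector $r\nabla\Phi^N_{s,t}(z)e$ differs from $\Phi^N_{s,t}(z+re)-\Phi^N_{s,t}(z)$ by $O(r^{1+\nu})$ in $L^q$. By~\eqref{eq:bare}, the latter difference has $t$-derivative $O(r^{\alpha'})$ in $L^q$. Taking $r=|t-t'|$ gives
\[
\|\nabla\Phi^N_{s,t}(z)-\nabla\Phi^N_{s,t'}(z)\|_{L^q}\le C_q|t-t'|^\nu.
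\]
By~\eqref{eq:mom1}, the inverse matrices satisfy the same two estimates.

Fix $s=\inf\cI$ and $\nu'<\nu$. By Kolmogorov's criterion and Fatou's lemma, almost surely $\nabla\Phi^N_{s,t}(z)$ and its inverse are bounded in $C^{\nu'}_{t,z}$ along a subsequence. By uniqueness, on $\Omega_J$ the maps $\Phi^N$ converge uniformly to the flow $\Phi$ of~\eqref{eq:chart}. Since $\partial_t\Phi=V(t,\Phi)$, the map $(t,z)\mapsto\Phi_{s,t}(z)$ is $C^{1,\nu'}$, with invertible $z$-derivative. Each $\Phi_{s,t}$ is onto, by backward existence.

Write $\Phi_{s,t}(x',0)=(\zeta(t,x'),\tau(t,x'))$. The matrix $\nabla\Phi$ is block triangular, so $(t,x')\mapsto(t,\zeta(t,x'))$ is a $C^{1,\nu'}$ local diffeomorphism. Near the point under consideration, $\partial_t\tau=1/U_1>0$. Thus $(\tau,x')$ are $C^{1,\nu'}$ local coordinates on $\T^d$, in which the flow of $U$ is translation in $\tau$. Any compact orbit segment outside $Z$ is covered by finitely many such charts, and the theorem follows.
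\end{proof}

\subsection{Proof of Theorem~\ref{t:upper}: iteration over scales}

Let $\tau_N=2^{-(1-2\alpha')N}$. If $T-s\le\tau_N$, then $\sum_mA_{j(m)}^2\le C$ and the right side of~\eqref{eq:mom1} is bounded. So Lemma~\ref{l:uniform} applies for every $\ep>0$.

By the observation after~\eqref{eq:comp}, $\Phi^{N-1}_{s,T}$ is obtained from the composition defining $\Phi^N_{s,T}$ by omitting the maps $G_m$ of scale $N$. Let $K_m$ be the difference of the two partial compositions at a point $z$. Its increment is $g_m(p)-g_m(p')$, with $p-p'=K_{m-1}$, if $j(m)<N$. It is $g_m(p)$ if $j(m)=N$. Lemma~\ref{l:step}(ii) and Lemma~\ref{l:gronwall}, with $r=2^{-N}$ and $\delta_m=CA_{j(m)}$, give
\[
\|\Phi^N_{s,t}(z)-\Phi^{N-1}_{s,t}(z)\|_{L^q}\le C_q2^{-N}\qquad\text{for }0\le t-s\le\tau_N.
\]
Apply Markov's inequality, with $q$ large, on a grid of mesh $4^{-N}$ in $(s,t,z)$, and use~\eqref{eq:lip} off the grid. Then sum over scales. Almost surely on $\Omega_J$, for every $\ep\in(0,1/2)$, all large $N$, and all $N'>N$,
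\begin{equation}\label{eq:NN}
\|\Phi^{N'}_{s,t}-\Phi^N_{s,t}\|_\infty\le C2^{-(1-\ep)N}\qquad\text{for }0\le t-s\le\tau_{N'}.
\end{equation}

Let $e_N$ be the supremum of $\tau_N^{-1}|z_t-\Phi^N_{s,t}(z_s)|$ over all solutions of~\eqref{eq:chart} and all $0\le t-s\le\tau_N$. Put $\mu=\liminf_N(-N^{-1}\log_2e_N)$. By~\eqref{eq:shadow}, $\mu\ge\alpha'>0$.

Fix $\delta>0$ and let $N'=\lceil(1+\delta)N\rceil$. Use~\eqref{eq:tele} with at most $2\tau_N/\tau_{N'}$ intervals of length at most $\tau_{N'}$, and then~\eqref{eq:NN}. This gives
\[
e_N\le C2^{\ep N}\big(e_{N'}+2^{-(1-\ep)N}/\tau_{N'}\big)\le C2^{\ep N}\big(e_{N'}+2^{-(2\alpha'-\delta-\ep)N}\big).
\]
As $\ep$ is arbitrary, $\mu\ge\min((1+\delta)\mu,\,2\alpha'-\delta)$. Since $\mu>0$ and $\delta$ is arbitrary, $\mu\ge2\alpha'$.

Thus any two solutions of~\eqref{eq:chart} with the same datum stay within $2\tau_Ne_N\le2^{-(1-o(1))N}$ for time $\tau_N$, uniformly in the datum. Take $\alpha'$ close to $\alpha$, use~\eqref{eq:transfer}, and cover $\mathcal K$ by finitely many charts. This proves the bound for small times. Enlarging $M$ gives it on $(0,1]$. \qed

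\subsection{Proof of Proposition~\ref{p:moments}: an exponential supermartingale}\label{ss:moments}

Let $z_t=\Phi^N_{s,t}(z)$. Let $\cC_m$ be the cone with vertex on this trajectory at time $s\vee(\theta_m-h_{j(m)})$, and put $\beta_m=\|w_m\|_{j(m),\cC_m}$. By (O1), the trajectory of $V_{m-1}$ from $(s,z)$ agrees with $z_t$ up to time $s\vee\theta_m$. So for $m'\le m$ it passes through the vertex of $\cC_{m'}$, and $\cC(t_-,\varphi^{m-1}_{s,t_-}(z))\subset\cC_{m'}$. Lemma~\ref{l:step}(iii) gives
\begin{equation}\label{eq:matrix}
\nabla G_m(Y_{m-1}(z))=I+\xi_m+O(\beta_m\Gamma_m),\qquad\E_{m-1}\xi_m=0,\qquad|\xi_m|\le C\beta_m.
\end{equation}

We claim that
\begin{equation}\label{eq:schur}
\sum_m\beta_m\Gamma_m\le C+C\sum_m\beta_m^2.
\end{equation}
The terms $2^{J-j}A_J$ contribute at most $C$, since there are at most $4\cdot2^{j-J}$ steps of scale $j$. Every other term pairs a step $m$ of scale $j$ with a step $m'$ of scale $k\le j$ such that $\theta_{m'}\le\theta_m<\theta_{m'}+5h_k$. For fixed $j,k$, each $m$ occurs in at most five pairs and each $m'$ in at most $C2^{j-k}$. Now sum the inequality
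\[
2^{k-j}\beta_m\beta_{m'}\le2^{(k-j)/2}\beta_m^2+2^{3(k-j)/2}\beta_{m'}^2
\]
to obtain~\eqref{eq:schur}.

For a unit vector $e$, let $e_m=\nabla Y_m(z)e$ and $\zeta_m=e_{m-1}\cdot\xi_me_{m-1}/|e_{m-1}|^2$. By~\eqref{eq:matrix},
\[
\log|e_m|\le\log|e_{m-1}|+\zeta_m+C\beta_m\Gamma_m.
\]
We have $e^{x-x^2}\le1+x$ for $|x|\le1/2$. Also $|2q\zeta_m|\le CqA_{j(m)}\le1/2$ for all but $C_q$ steps. Since $\E_{m-1}\zeta_m=0$, it follows that $\E\exp\sum_{i\le m}(2q\zeta_i-4q^2\zeta_i^2)\le C_q$. By~\eqref{eq:schur} and Cauchy--Schwarz, for any event $\Omega$,
\begin{equation}\label{eq:exp}
\E\big[|e_m|^q\one_\Omega\big]\le C_q\,\E\Big[\exp\Big(C_q\sum_i\beta_i^2\Big)\one_\Omega\Big]^{1/2}.
\end{equation}
The inverse transposes of the matrices~\eqref{eq:matrix} have the same form, so~\eqref{eq:exp} also holds for $\nabla Y_m(z)^{-T}e$. The bound $\beta_i\le2A_{j(i)}$ now gives~\eqref{eq:mom1}.

For~\eqref{eq:mom2}, take $\Omega=\Omega_J$ and note that $\sum_ma_{j(m)}^2\le(T-s)S_N+C$. By Lemma~\ref{l:trunc}, on $\Omega_J$ the scales with $a_j=\bar a_j$ contribute at most $32\sum_ma_{j(m)}^2+2$ to $\sum_m\beta_m^2$. The first steps of all the scales together contribute at most $C$.

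Let $m=(j,\ell)$ be any remaining step, and let $m^-$ be the number of the step $(j,\ell-1)$. Put $b_m=1\wedge\|\hat w_m\|^2_{j,\cC_m}$, which equals $\beta_m^2$ on $\Omega_J$. By (O1), $\cC_m$ is $\cG_{m^--1}$-measurable. The steps strictly between $m^-$ and $m$ reveal only other scales, so $b_m':=\E_{m-1}b_m$ is $\cG_{m^-}$-measurable. The restriction of $u^j$ to the slab over $I_m$ is independent of $\cG_{m^--1}$, and $\cC_m$ meets this slab in a set of diameter $O(2^{-j})$. Jensen's inequality therefore gives $\E_{m^--1}b'_m\le Ca_j^2$.

For any adapted sequence $x_m\in[0,1]$ and any $\Lambda>0$, we have $\E_{m-1}e^{2\Lambda x_m}\le\exp(e^{2\Lambda}\E_{m-1}x_m)$. So, by Cauchy--Schwarz,
\[
\E\exp\Big(\Lambda\sum x_m\Big)\le\Big(\E\exp\Big(e^{2\Lambda}\sum\E_{m-1}x_m\Big)\Big)^{1/2}.
\]
Apply this first to $b_m$, and then to $b_m'$ placed at index $m^-$. We obtain
\[
\E\exp\Big(C_q\sum b_m\Big)\le\exp\Big(C_q'\sum_ma_{j(m)}^2\Big).
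\]
With~\eqref{eq:exp}, this proves~\eqref{eq:mom2}. \qed

\section{Ill-posedness below the threshold: stationary fields}\label{s:ill}

We now assume the hypotheses of Theorem~\ref{t:lower}. Let $\sigma$ be a sufficiently small absolute multiple of $\alpha$, and set
\[
\gamma:=1-2\alpha,\qquad\eta:=\tfrac14\sigma\min(\gamma,2\alpha),\qquad\alpha':=\alpha-\eta/8.
\]
By Assumption~\ref{a:nd}(i) and a union bound, $\|u^j\|_j$ has $L^p$ norm at most $C_p2^{-(\alpha-d/p)j}$ for every $p$. So~\eqref{eq:H} holds for every exponent below $\alpha$, and Sections~\ref{s:setup} and~\ref{s:step} apply. Markov's inequality also gives
\begin{equation}\label{eq:tiny}
\E\|w^{j,\ell}-\hat w^{j,\ell}\|_j^2\le C_k2^{-kj}\qquad\text{for every }k.
\end{equation}

We drop the clock coordinate, so that $z\in\R^{d-1}$ and $F(v)=v'/v_1$ on $\cV_\lambda$. Fix $y=(s_0,y')$, center $\cI$ at $s_0$, and let $T=\sup\cI$. On $\{U(y)\ne0\}$ we may assume $v_*:=U^J(y)\in\cV_{2\lambda}$. Within distance $O(2^{-J})$ of $y$, all the fields $U_m$ and $U^N$ equal $v_*+O(A_J)$, and so take values in $\cV_\lambda$.

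The theorem follows from the next proposition, proved in Sections~\ref{ss:lyap}--\ref{ss:sum}.

\begin{proposition}\label{p:exit}
Let $\rho_1\le c2^{-J}$ and $2^{-N}\le c\rho_0$. Let $s\in\cI$ with $s<T$, and let $z,z'\in B(y',2^{-J})$ with $2\rho_0\le|z-z'|\le\rho_1/2$. There are random curves $z_t,z'_t$, issued from $z,z'$ at time $s$, and a random time $t^*\in[s,T]$ with
\[
\E(t^*-s)\le C\rho_1^\gamma,
\]
such that the following holds.
\begin{enumerate}
\item[(a)] In case \textup{(a)}, both curves are trajectories of $V^N$. If $t^*<T$, then $|z_{t^*}-z'_{t^*}|\notin(2\rho_0,\rho_1/2)$.
\item[(b)] In case \textup{(b)}, both are trajectories of $V^N$, except that the second has finitely many jumps, of expected total length at most $C\rho_0^{1-\gamma}$. If $t^*<T$, then $|z_{t^*}-z'_{t^*}|\ge\rho_1/2$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{t:lower}}

Fix $\tau\le c2^{-J}$ and $\rho_1\le c2^{-J}$.

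\emph{Excluding collisions in case (a).} Near $y$ we have $\partial_tU^N_1+\nabla_z\cdot(U_1^NV^N)=\nabla\cdot U^N=0$. So the Jacobian determinant of $\Phi^N_{s,t}$ is a ratio of two values of $U_1^N$, and lies in $[1/2,2]$. Two trajectories that come within $2\rho_0$ are within $C\rho_0$ at some time in $s+\rho_0\Z$. The pairs $(z,z')\in B(y',2^{-J})^2$ for which this happens thus have measure at most $C\rho_0^{-1}\rho_0^{d-1}$. This tends to zero with $\rho_0$, because $d\ge3$.

For $x=(s,z)$ and $k\in\R^{d-1}$, let $E_N(x,k)$ be the event that the trajectories of $V^N$ from $(s,z)$ and $(s,z+k)$ reach distance $\rho_1/2$ by time $s+\tau$. Apply Proposition~\ref{p:exit} and Markov's inequality, and let $N\to\infty$ and then $\rho_0\to0$. For all small $\ep,\ep'>0$,
\begin{equation}\label{eq:avg}
\liminf_{N\to\infty}\fint_{B(y,\ep)}\fint_{|k|\le\ep'}\P(E_N(x,k))\,dk\,dx\ge1-C\rho_1^\gamma/\tau.
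\end{equation}

\emph{The ODE.} In case (a),~\eqref{eq:avg} provides $N_i\to\infty$, and pairs of starting points converging to $y$, whose trajectories separate to $\rho_1/2$ within time $\tau$ with probability at least $1-C\rho_1^\gamma/\tau-o(1)$. In case (b), Proposition~\ref{p:exit} provides the same for curves with jumps. If $\rho_0\to0$ fast enough along the sequence, the total length of the jumps tends to zero almost surely.

In either case, separation occurs for infinitely many $i$ with probability at least $1-C\rho_1^\gamma/\tau$. On that event, Arzel\`a--Ascoli gives two solutions of~\eqref{eq:chart} from $y$ that are at distance at least $\rho_1/2$ at some time in $[s_0,s_0+\tau]$. Take $\rho_1=2^{-n}$ and $\tau=n^22^{-\gamma n}$. By Borel--Cantelli and~\eqref{eq:transfer}, almost surely on $\Omega_J$,
\[
\sup\{R_t(y):t\le Cn^22^{-\gamma n}\}\ge c2^{-n}\qquad\text{for all large }n.
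\]
This is the lower bound in~\eqref{eq:rate}. The upper bound is Theorem~\ref{t:upper}, applied with exponents increasing to $\alpha$.

\emph{The continuity equation.} Assume case (a), and let $X^N$ be the volume preserving flow of $\sum_{j\le N}u^j$. Suppose that, for a given realization, bounded solutions of~\eqref{eq:pde} on $[0,h]$ are unique. We recall why $X^N$ is then Cauchy in $L^1(\T^d;C([0,h];\T^d))$; compare~\cite{Amb}.

With $x$ uniformly distributed, take a limit point of the laws of $(X^N(x),X^{N'}(x))$ as $N,N'\to\infty$. It is carried by pairs $(X,X')$ of integral curves with $X_0=X_0'$, and each curve has uniform one-time marginals. Suppose it is not carried by the diagonal. Then for some time $t$ and disjoint balls $B,B'$, the set $\{X_t\in B,\ X'_t\in B'\}$ has positive mass. Restrict the measure to this set. The marginals of $X$ and of $X'$ are distinct solutions of~\eqref{eq:pde}, bounded by $1$, with the same datum. This is a contradiction.

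Let $\Omega^*$ be the event that $X^N$ is Cauchy, and take $\tau\le ch$. By~\eqref{eq:transfer} and continuity of translations in $L^1$,
\[
\lim_{\ep'\to0}\limsup_{N\to\infty}\fint_{B(y,\ep)}\fint_{|k|\le\ep'}\one_{E_N(x,k)}\,dk\,dx=0\qquad\text{on }\Omega^*\cap\Omega_J.
\]
With~\eqref{eq:avg} and Fatou's lemma, this gives $\P(\Omega^*\cap\Omega_J)\le C\rho_1^\gamma/\tau$. Letting $\rho_1\to0$ shows that this probability is zero. A union over rational $y$ and $h$ finishes the proof. \qed

\subsection{A Lyapunov function for the two-point motion}\label{ss:lyap}

For $v\in\R^d$ and $D\in\R^{d-1}$ with $r=|D|\le1/4$, put $B=DF(v)$ and
\[
\cA_j^v(D):=\int_{|t|\le2^{-j}}B\big[2Q_j(t,tF(v))-Q_j(t,tF(v)+D)-Q_j(t,tF(v)-D)\big]B^T\,dt.
\]
This matrix is symmetric, since $Q_j(-x)=Q_j(x)^T$. By stationarity, $|\nabla^kQ_j|\le C2^{(k-2\alpha)j}$ for $k\le4$. The two terms containing $D$ vanish when $r\ge C2^{-j}$. So, with $\delta_j:=r\wedge2^{-j}$,
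\begin{equation}\label{eq:Abound}
|\cA^v_j|+r|\nabla_D\cA^v_j|+r^2|\nabla_D^2\cA^v_j|+|\nabla_v\cA_j^v|\le C2^{\gamma j}\delta_j^2.
\end{equation}
The integrand defining $\cA_j^v$ is the covariance function of the integrand below, and is $O(4^{(1-\alpha)j}\delta_j^2)$. Hence, for $h\le1/4$,
\begin{equation}\label{eq:cov}
\operatorname{Cov}\int_0^hB\big[u^j(t,tF(v)+D)-u^j(t,tF(v))\big]dt=h\cA_j^v(D)+O(4^{-\alpha j}\delta_j^2).
\end{equation}

Let $\cA:=\sum_{j\ge1}\cA_j^{v_*}$. Taking $h=1/4$ in~\eqref{eq:cov} shows that $\cA_j^{v_*}\ge-C4^{-\alpha j}r^2I$ for every $j$. The map $B^T$ is a uniformly invertible map onto $v_*^\perp$. So Assumption~\ref{a:nd}(ii) gives $\cA_j^{v_*}\ge cr^{2-\gamma}I$ for the smallest $j$ with $r\ge C2^{-j}$, if $r$ is small. Thus there is $r_0>0$, uniform in $v_*$, such that
\begin{equation}\label{eq:elliptic}
\cA(D)\ge cr^{2-\gamma}I,\qquad|\nabla^k\cA(D)|\le Cr^{2-\gamma-k}\quad(k\le2),\qquad0<r\le8r_0.
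\end{equation}

\begin{lemma}\label{l:lyap}
For each $\rho_0<r_0$ there is a function $f\ge0$ on $\{\rho_0/2\le|D|\le2r_0\}$ with
\[
\tfrac12\cA:\nabla^2f\ge1,\qquad|\nabla^kf|\le C|D|^{\gamma-k}\quad(0\le k\le3),
\]
where $C$ is independent of $\rho_0$. In case \textup{(b)}, $f$ is homogeneous of degree $\gamma$ and $f\ge c|D|^\gamma$.
\end{lemma}

\begin{proof}
In case (b), $\cA$ is a scalar multiple of $\Sigma=BB^T$. Take $f=C|\Sigma^{-1/2}D|^\gamma$. Then $\Sigma:\nabla^2f=C\gamma(\gamma+d-3)|\Sigma^{-1/2}D|^{\gamma-2}$, and~\eqref{eq:elliptic} gives the claim.

In case (a), the divergence in $D$ of $BQ_j(t,tF(v_*)+D)$ is a constant multiple of the total $t$-derivative of the first row of $Q_j(t,tF(v_*)+D)$. This integrates to zero. So $\cA$ is divergence-free, and $\cA:\nabla^2=\nabla\cdot\cA\nabla$. Let $\mu=(d-1-\gamma)/2>0$. On $\{\rho_0/8<|D|<8r_0\}$, solve
\[
-\nabla\cdot\cA\nabla H=|D|^{-\gamma-\mu}
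\]
with zero boundary values. Then $H\ge0$.

Fix $r\in[\rho_0/2,2r_0]$ and let $\phi=\min(|D|/r,r/|D|)^\ep$. Testing with $\phi^2H$ gives
\[
\int\cA\nabla(\phi H)\cdot\nabla(\phi H)\le\int\phi^2H|D|^{-\gamma-\mu}+C\ep^2\int|D|^{-\gamma}\phi^2H^2.
\]
By~\eqref{eq:elliptic} and Hardy's inequality $\mu^2\int|D|^{-\gamma}g^2\le\int|D|^{2-\gamma}|\nabla g|^2$, the left side is at least $c\int|D|^{-\gamma}\phi^2H^2$. For a small fixed $\ep$ we conclude that
\[
\int|D|^{-\gamma}\phi^2H^2\le C\int\phi^2|D|^{-(d-1)}\le C.
\]
So the mean of $H^2$ over $\{r/4\le|D|\le4r\}$ is at most $Cr^{-2\mu}$. Rescaled interior Schauder estimates give $|\nabla^kH|\le Cr^{-\mu-k}$ on $|D|=r$, for $k\le3$.

For $|D_0|=r$, compare $H$ on $B(D_0,r/2)$ with $cr^{-\mu-2}(r^2/4-|D-D_0|^2)$. This gives $H(D_0)\ge cr^{-\mu}$. By convexity of $x\mapsto x^{-\gamma/\mu}$,
\[
\cA:\nabla^2\big(H^{-\gamma/\mu}\big)\ge\tfrac\gamma\mu H^{-\gamma/\mu-1}|D|^{-\gamma-\mu}\ge c.
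\]
Take $f=CH^{-\gamma/\mu}$.
\end{proof}

Define
\[
\psi_j:=\tfrac12\cA_j^{v_*}:\nabla^2f,\qquad\omega_j(r):=2^{\gamma j}\delta_j^2r^{\gamma-2}=\min\big((2^jr)^\gamma,(2^jr)^{\gamma-2}\big).
\]
For $\rho_0\le r=|D|\le\rho_1$, the bound~\eqref{eq:Abound} and the hypotheses of Proposition~\ref{p:exit} give
\begin{equation}\label{eq:psi}
|\psi_j|+r|\nabla\psi_j|\le C\omega_j,\qquad\sum_j\omega_j\le C,\qquad\sum_{J<j\le N}\psi_j\ge\tfrac34.
\end{equation}
The first two bounds hold on the whole domain of $f$.

\subsection{The drift of a single step}

\begin{lemma}\label{l:drift}
Let $m$ be a step of scale $j$. Let $p,p'$ be $\cG_{m-1}$-measurable points with $|p-y'|\le C2^{-J}$. Suppose $D=p-p'$ has length $r\in[\rho_0,\rho_1]$, and put
\[
\pi_m:=\E_{m-1}f\big(G_m(p)-G_m(p')\big)-f(D).
\]
Then $|\pi_m|\le C\kappa_j^2\rho_1^\gamma$. If $I_m\subset[s,T]$, then also
\begin{equation}\label{eq:drift}
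\pi_m\ge h_j\big(\psi_j(D)-C\kappa_J\omega_j(r)-C2^{-cj}\big)-\rho_1\mathcal E_m,
\end{equation}
where $\mathcal E_m\ge0$ and $\sum_m\E\mathcal E_m\le C$.
\end{lemma}

\begin{proof}
\emph{Step 1: scales far from $r$.} Let $\Delta=g_m(p)-g_m(p')$. By Lemma~\ref{l:step}(ii),
\begin{equation}\label{eq:size}
|\Delta|\le C\kappa_j\delta_j\le r/4,\qquad|\E_{m-1}\Delta|\le C\kappa_j^2\delta_j.
\end{equation}
Taylor's formula gives $|\pi_m|\le C\kappa_j^2r^{\gamma-1}\delta_j$, which proves the first claim. It also gives
\[
|\pi_m|\le Ch_j2^{2\eta j}\min\big((2^jr)^\gamma,(2^jr)^{-2\alpha}\big).
\]
If $|\log_2(2^jr)|\ge\sigma j$, the minimum is at most $2^{-4\eta j}$, and so is $\omega_j(r)$. Then~\eqref{eq:drift} holds. We may therefore assume $|\log_2(2^jr)|<\sigma j$.

\emph{Step 2: expansion around straight lines.} Write $a=2^{-\alpha j}$ and $w=w_m$. In this step $O^*$ hides a factor $C2^{n\sigma j}$, where $n$ is an absolute integer. We choose $\sigma$ so that $n\sigma\le\alpha/2$ in every occurrence.

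Let $z,z'$ be the preimages of $p,p'$ under $\varphi^{m-1}_{t_-,T}$. Put
\[
v=U_{m-1}(t_-,z),\quad B=DF(v),\quad P=\nabla\varphi^{m-1}_{t_-,T}(z),\quad l_z(t)=\big(t,z+(t-t_-)F(v)\big),
\]
and define $l_{z'}$ with the same $v$. Use the notation $z_t,\bar z_t,W$ of the proof of Lemma~\ref{l:step}. For $t\ge t_-$, both $\nabla U_{m-1}$ and $\nabla^2\varphi^{m-1}_{t,T}$ are $O^*(a2^j)$. So for $t\in I_m$, and within distance $O^*(2^{-j})$ of $z$,
\begin{gather*}
U_{m-1}=v+O^*(a),\qquad\nabla\varphi^{m-1}_{t,T}=P+O^*(a),\\
W=DF(U_{m-1})w+\tfrac12D^2F(v)[w,w]+O^*(a^3).
\end{gather*}
It follows, using~\eqref{eq:AG}, that
\[
(t,\bar z_t)=l_z(t)+O^*(a2^{-j}),\qquad z_t-\bar z_t=\int_{t_-}^tBw(l_z(t'))\,dt'+O^*(a^22^{-j}).
\]
Now expand the integrand of~\eqref{eq:AG}, with final time $T$, around $\bar z_t$. Changing the argument of $\nabla\varphi^{m-1}_{t,T}$ or of $DF(U_{m-1})$ from $z_t$ to $\bar z_t$ changes the integrand by $O^*(a^3)$. We obtain
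\[
g_m(p)=\int_{I_m}\nabla\varphi^{m-1}_{t,T}(\bar z_t)\big(DF(U_{m-1})w\big)(t,\bar z_t)\,dt+P\Theta_z+O^*(a^32^{-j}),
\]
where
\[
\Theta_z:=\frac12\int_{I_m}D^2F(v)[w,w](l_z(t))\,dt+\iint_{t_-<t'<t<t_+}B\nabla_zw(l_z(t))\,Bw(l_z(t'))\,dt'\,dt.
\]
The first term of $g_m(p)$ has zero conditional mean. The same expansion holds for $g_m(p')$, with the same $P$ and $v$. With $\Xi:=\int_{I_m}B[w(l_z(t))-w(l_{z'}(t))]\,dt$, we get
\[
\E_{m-1}\Delta=P\,\E_{m-1}(\Theta_z-\Theta_{z'})+O^*(a^32^{-j}),\qquad\Delta=P\Xi+O^*(a^22^{-j}).
\]
Expand $f$ to third order. Since $a^32^{-\gamma j}=a2^{-j}$,
\begin{equation}\label{eq:taylor}
\pi_m=\nabla f(D)\cdot P\,\E_{m-1}(\Theta_z-\Theta_{z'})+\tfrac12\nabla^2f(D):P\,\E_{m-1}[\Xi\otimes\Xi]P^T+O^*(a2^{-j}).
\end{equation}
The last term is $O(h_j2^{-\alpha j/2})$.

\emph{Step 3: averaging.} Let $I^\circ=[t_-+2^{-j},t_-+h_j]$. By~\eqref{eq:support}, $w$ is supported over $I^\circ$ and the two adjacent \emph{layers} of length $2^{-j}$, and $\hat w_m=u^j$ over $I^\circ$. In $\Xi$, $\Theta_z$, and $\Theta_{z'}$, replace $w$ by $u^j$ over $I^\circ$. This changes~\eqref{eq:taylor} by at most $C2^{Cj}\E_{m-1}(e_m+e_m^2)$, where $e_m=\|w_m-\hat w_m\|_j$. Since $4^j\rho_1\ge1$, the bound~\eqref{eq:tiny} shows that this is at most $\rho_1\mathcal E_m$, with $\mathcal E_m$ as claimed.

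Let $k\in\{0,1\}$. The integral of $\nabla^kw$ over a layer, along either line, is $O(A_j2^{(k-1)j})$. The difference between the two lines is $O(A_j2^{kj}\delta_j)$. The integrals of $\nabla^ku^j$ over $I^\circ$ obey the same bounds in conditional $L^2$, with an extra factor $L_j^{1/2}$. Indeed, over $I^\circ$ the field $u^j$ is independent of $\cG_{m-1}$, centered, and of range $2^{-j}$.

Split the integrals in $\Theta_z$ and $\Theta_{z'}$ accordingly. The parts involving only $I^\circ$ have the same conditional mean on both lines, by stationarity. Each mixed part is a product of a layer integral and an integral over $I^\circ$. The parts involving only layers differ between the lines by $O(A_j^2\delta_j)$. Treating $\Xi$ in the same way and using~\eqref{eq:cov}, we get
\begin{align*}
|\E_{m-1}(\Theta_z-\Theta_{z'})|&\le CL_j^{1/2}A_j^2\delta_j,\\
\big|\E_{m-1}[\Xi\otimes\Xi]-h_j\cA_j^v(z-z')\big|&\le CL_j^{1/2}A_j^2\delta_j^2.
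\end{align*}
These errors contribute at most $CL_j^{1/2}A_j^22^{-\gamma j}=Ch_j2^{-\eta j/4}$ to~\eqref{eq:taylor}.

Finally, $|P-I|+|v-v_*|\le C\kappa_J$ and $|z-z'-D|\le C\kappa_Jr$. By~\eqref{eq:Abound}, the remaining term of~\eqref{eq:taylor} is $h_j(\psi_j(D)+O(\kappa_J\omega_j(r)))$. This proves~\eqref{eq:drift}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:exit}: summing the drifts}\label{ss:sum}

\emph{The curves.} Start from $p_0=Y_0(z)$ and $p_0'=Y_0(z')$. Set $p_m=G_m(p_{m-1})$, $p_m'=G_m(p'_{m-1})$, and $D_m=p_m-p_m'$.

In case (a), stop at the first index $m^*$ with $|D_{m^*}|\notin(\rho_0,\rho_1)$, and put $k_m=0$. In case (b), stop when $|D_{m^*}|\ge\rho_1$. In that case, whenever a step gives $|D_m|<\rho_0$, push $p'_m$ directly away from $p_m$ until $|D_m|=\rho_0$, and let $k_m$ be the length of the push. A push is no longer than the preceding change of $D$. It increases $f(D_m)$ by at least $c\rho_0^{\gamma-1}k_m$.

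Put $t^*=s\vee\theta_{m^*}$. If the process never stops, put $m^*=M$ and $t^*=T$. For $t\in[s,t^*]$, let $m(t)$ be the number of steps $m\le m^*$ with $\theta_m\le t$. Define
\[
z_t=\varphi^{m(t)}_{T,t}(p_{m(t)}),\qquad z'_t=\varphi^{m(t)}_{T,t}(p'_{m(t)}),\qquad D(t)=D_{m(t)},
\]
and continue the curves after $t^*$ by the flow of $V^N$. By (O1), they solve the equation for $V^N$ between reveal times. Since $\varphi^m_{T,t}\circ G_m=\varphi^{m-1}_{T,t}$ for $t\le t_-$, jumps come only from pushes. By Lemma~\ref{l:step}(i), the jumps have total length at most $2\sum k_m$, and $|z_{t^*}-z'_{t^*}|$ is within a factor $2$ of $|D_{m^*}|$. It remains to prove
\begin{equation}\label{eq:goal}
\E(t^*-s)+\rho_0^{\gamma-1}\,\E\sum_{m\le m^*}k_m\le C\rho_1^\gamma.
\end{equation}

\emph{A Riemann sum.} Let $\pi_m$ be as in Lemma~\ref{l:drift}, for the points $p_{m-1},p'_{m-1}$. Call a step $m\le m^*$ of scale $j$ \emph{regular} if $I_m\subset[s,T]$ and its \emph{window} $[\theta_m,\theta_m+h_j]$ lies in $[s,t^*)$. There are at most $C$ other steps $m\le m^*$ of each scale. By Lemma~\ref{l:drift}, together they contribute $O(\rho_1^\gamma)$ to $\sum\pi_m$.

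Let $m$ be regular, and let $t$ lie in its window. At most two steps of each scale $k\le j$, and at most $2h_j/h_k$ steps of each scale $k>j$, are revealed in this window. By~\eqref{eq:size} and the discrete Gr\"onwall inequality,
\[
|D(t)-D_{m-1}|\le C\kappa_J|D_{m-1}|+C\kappa_j2^{-j}.
\]
If $|D_{m-1}|\ge\kappa_j^{1/2}2^{-j}$, the relative change is $O(\kappa_J^{1/2})$. Otherwise $\omega_j\le C\kappa_j^{\gamma/2}$ at both points. In either case,~\eqref{eq:psi} and~\eqref{eq:drift} give
\[
\pi_m\ge\int_{\theta_m}^{\theta_m+h_j}\big(\psi_j(D(t))-C\kappa_J^{1/2}\omega_j(|D(t)|)-C2^{-cj}\big)\,dt-\rho_1\mathcal E_m.
\]

The regular windows of scale $j$ cover $[s,t^*)$ up to a set of measure $O(h_j)$. On that set $|\psi_j|\le C2^{\gamma j}\rho_1^\gamma$, and $\sum_jh_j2^{\gamma j}\le C$ because $\eta<2\alpha$. Sum over $m$ and use~\eqref{eq:psi}. For $J$ large,
\[
\sum_{m\le m^*}\pi_m\ge\tfrac12(t^*-s)-C\rho_1^\gamma-\rho_1\sum_m\mathcal E_m.
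\]
On the other hand, $\{m\le m^*\}\in\cG_{m-1}$, so
\[
\E\sum_{m\le m^*}\big(\pi_m+c\rho_0^{\gamma-1}k_m\big)\le\E f(D_{m^*})\le C\rho_1^\gamma.
\]
The last two displays give~\eqref{eq:goal}. \qed

\end{document}
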